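\documentclass[12pt]{amsart}
\usepackage[margin=26truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage[nameinlink,capitalize,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\db}{\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Balanced metrics through arbitrary singular transitions}
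\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every small smoothing of a compact normal complex space carries a balanced metric, provided that the space is bimeromorphic to a balanced manifold satisfying the $\partial\db$-lemma. The dimension and the singularities are arbitrary. This answers affirmatively the question of Fu, Li and Yau on singular transitions. The main analytic point is an $L^2$-estimate, uniform along the degeneration, for the $(2,0)$-part of an exact current whose $(1,1)$-part is positive. Following Sun's treatment of torsion along the Chern-Ricci flow, we integrate by parts against forms which are closed near the singular set, so that every error term lies in the non-degenerate region. We also prove a pull-back theorem for positive pluriharmonic currents on compact normal spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

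A Hermitian metric $\omega$ on a complex manifold of dimension $n$ is \emph{balanced} if $d\omega^{n-1}=0$. Michelsohn \cite{Mic82} characterized the compact manifolds carrying such a metric in terms of positive currents. Balanced metrics survive operations which destroy the K\"ahler condition. Their existence is a bimeromorphic invariant, by Alessandrini and Bassanelli \cite{AB95,AB96}. It also persists under small deformations of manifolds satisfying the $\partial\db$-lemma, by Wu \cite{Wu06}; see also \cite{FY11}.

A \emph{singular transition} $Y\to X_0\rightsquigarrow X_t$ combines the two operations: one contracts a compact manifold $Y$ bimeromorphically onto a normal space $X_0$, and then smooths $X_0$. Reid \cite{Rei87} proposed that such transitions connect all Calabi-Yau threefolds, and in general they lead out of the K\"ahler category. Fu, Li and Yau \cite{FLY12} constructed balanced metrics on $X_t$ when $Y$ is a K\"ahler Calabi-Yau threefold and the contracted locus is a disjoint union of $(-1,-1)$-curves. Their metrics underlie the later work on the geometry of conifold transitions \cite{CPY24,FPS24,Col25}. They asked about the general case.

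\begin{question}\cite[Question 1.5]{FLY12}\label{question}
Let $Y\to X_0\rightsquigarrow X_t$ be a singular transition, where $Y$ is balanced and satisfies the $\partial\db$-lemma. Is $X_t$ balanced for all sufficiently small $t\neq0$?
\end{question}

Fu, Li and Yau thought a positive answer unlikely in this generality, and singled out threefolds as the more promising case. The published positive results that we know of cover three situations. If $X_0$ is smooth, one can use Wu's argument. If $X_0$ is K\"ahler with rational singularities, then $X_t$ is even K\"ahler \cite{Bin83,Nam01}. The third is the nodal case of \cite{FLY12}, whose proof depends on the explicit Ricci-flat metrics on the conifold and its smoothings. Our first main result shows that the answer is always yes.

\begin{theorem}\label{main}
Let $\pi:\cX\to B$ be a proper flat holomorphic map of complex spaces, and let $0\in B$. Suppose that $X_0=\pi^{-1}(0)$ is connected and normal, of dimension $n\geq2$, and bimeromorphic to a compact balanced manifold satisfying the $\partial\db$-lemma. Then for all $t$ near $0$ such that $X_t=\pi^{-1}(t)$ is smooth:
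\begin{enumerate}
\item $X_t$ admits a balanced metric;
\item more precisely, every exact real current of degree $2$ on $X_t$ whose $(1,1)$-component is $\geq0$ vanishes.
\end{enumerate}
\end{theorem}

We do not assume that the singularities are isolated, rational or $\mathbb Q$-Gorenstein, nor that $X_0$ is bimeromorphic to a K\"ahler manifold. The latter case is already worth recording.

\begin{corollary}
Every small smoothing of a compact normal space in the Fujiki class $\mathcal C$, in particular of a normal projective or Moishezon variety, is balanced. Hence no family of non-balanced manifolds, such as Hopf or Calabi-Eckmann manifolds, degenerates to such a space.
\end{corollary}

\begin{example}
A general Clemens manifold is not in the class $\mathcal C$, but it is balanced \cite{FLY12} and satisfies the $\partial\db$-lemma \cite{Fri19}. So \cref{main} applies to any further singular transition of it.
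\end{example}

\begin{example}\label{ex:cone}
Let $X_0\subset\mathbb P^3$ be the cone over a smooth plane quartic $C$. Its regular locus is the total space of $\mathcal O_C(1)$ and carries a nowhere vanishing holomorphic $2$-form $\Omega$. This form is exact, because it restricts to zero on $C$. Thus the analogue of \cref{main}(2) fails on the regular locus of $X_0$. Taking products, we see the same behavior in every dimension. It is caused by non-rational singularities in codimension two, and it is the main difficulty in \cref{main}.
\end{example}

\begin{remark}
The $\partial\db$-lemma cannot be dropped from the hypotheses, because the Iwasawa manifold has non-balanced small deformations \cite{AB90}. Neither can normality, because Hopf surfaces degenerate to non-normal rational surfaces \cite{Kod68}. Our proof is by duality and gives no description of the metrics as $t\to0$.
\end{remark}

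We use the approach through Michelsohn's criterion which is proposed, and left open, in the introduction of \cite{FLY12}. If the theorem fails, there are exact currents
$$
R_j=T_j+\sigma_j+\bar\sigma_j\neq0
$$
on fibers $X_{t_j}$, with $t_j\to0$, $T_j\geq0$ and $\sigma_j$ of type $(2,0)$. After rescaling they converge to a nonzero exact current $R=T+\sigma+\bar\sigma$ on the regular locus of $X_0$. By \cref{ex:cone} this is not yet a contradiction. We must use the smoothing to show that $\sigma$ has no poles on a resolution.

The idea for this comes from Sun's work \cite{Sun26} on the Chern-Ricci flow. There the initial metric is assumed to be K\"ahler near the locus where the flow degenerates. The torsion terms in Green's formula are then supported where the geometry is uniformly controlled, and they are handled by localized integration by parts and a compactness argument. We apply the same principle to a different identity. On a compact K\"ahler manifold, a smooth exact form $R=T+\sigma+\bar\sigma$ satisfies
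\begin{equation}\label{eq:HR}
0=\int R^2\wedge\omega^{n-2}=\int T^2\wedge\omega^{n-2}+2\int\sigma\wedge\bar\sigma\wedge\omega^{n-2},
\end{equation}
so $T\geq0$ forces $\sigma=0$. Identities of this kind are familiar from \cite{Buc99,Lam99,FS05}. In our situation no K\"ahler metric is available. However, the singular set has codimension at least two, so the substitute for Sun's hypothesis holds automatically: there are enough positive $(n-2,n-2)$-forms which are closed near the singular set. With such a form in place of $\omega^{n-2}$, the error in \eqref{eq:HR} is supported in the non-degenerate region. After a regularization which preserves positivity, this gives a uniform $L^2$-bound for $\sigma_j$ across the singularities. An extension theorem of Kebekus and Schnell \cite{KS21} then removes the poles.

The current $T$ must be transferred to a resolution as well. Our second main result does this. For smooth $X$ it goes back to Alessandrini and Bassanelli, and we use their theorem in the proof.

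\begin{theorem}\label{pullback}
Let $X$ be a compact connected normal complex space, and let $\mu:Y\to X$ be a log resolution obtained by blowing up an ideal supported on the singular locus. Let $T$ be a positive pluriharmonic $(1,1)$-current on $X$. Then $T|_{X_{\rm reg}}$ has finite mass on $Y$, and its extension by zero is pluriharmonic on $Y$.
\end{theorem}

Section 2 contains the results that we quote and the test forms used throughout. In Section 3 we construct the limit current. Section 4 proves \cref{pullback} and a negativity lemma. Section 5 reduces \cref{main} to the $L^2$-estimate, which is proved in Section 6.

\section{Preliminary results on currents}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\db$, and call a current \emph{pluriharmonic} if it is $dd^c$-closed. Throughout, $X$ is a compact connected normal space of dimension $n\geq2$, $Z$ is its singular locus, and $V=X\setminus Z$. Thus $\dim Z\leq n-2$. Smooth forms on a complex space are local restrictions of smooth forms under embeddings in $\C^N$, and $\beta$ denotes a Hermitian metric. A \emph{positive pluriharmonic $(1,1)$-current on $X$} is a positive $(1,1)$-current on $V$, of finite mass, whose extension by zero is pluriharmonic in local embeddings of $X$.

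A \emph{log resolution} is a modification $\mu:Y\to X$, with $Y$ smooth, which is an isomorphism over $V$ and for which $E=\mu^{-1}(Z)=\bigcup E_i$ is a simple normal crossing divisor. By Hironaka's theorem we may, and do, fix one which is the blow-up of an ideal $\cI$ with zero set $Z$. Then $\cI\mathcal O_Y=\mathcal O_Y(-D)$, where $D=\sum d_iE_i$ and all $d_i>0$. If $g_1,\dots,g_l$ generate $\cI$ on an open set $O$, then on $\mu^{-1}(O)$
\begin{equation}\label{eq:theta}
dd^c\log\sum|g_a|^2=[D]+\theta,
\end{equation}
where $\theta$ is smooth, closed, semipositive, and positive along the fibers of $\mu$.

We shall use five known results.

\begin{theorem}\cite{Mic82}\label{Mic}
A compact complex manifold is balanced if and only if no nonzero positive $(1,1)$-current is the $(1,1)$-component of an exact real current.
\end{theorem}

\begin{theorem}\cite{Bas94}\label{Bas}
Let $P$ be a positive pluriharmonic current of bidimension $(q,q)$ on a complex manifold, and let $W$ be an analytic subset. If $\dim W<q$, then $\one_WP=0$. If $W$ has pure dimension $q$, then $\one_WP=\ell[W]$, where $\ell\geq0$ is weakly plurisubharmonic, that is, plurisubharmonic on $W_{\rm reg}$ and locally bounded above on $W$.
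\end{theorem}

\begin{theorem}\cite{DEE03}, \cite[Theorem 1.3]{DS07}\label{DEE}
Let $P$ be a positive pluriharmonic current on the complement of an analytic subset $W$ of a complex manifold, with locally finite mass near $W$. If $\hat P$ is its extension by zero, then $-dd^c\hat P$ is a closed positive current supported on $W$.
\end{theorem}

\begin{theorem}\cite{AB95,AB96}\label{AB}
Let $f:M'\to M$ be a proper modification of complex manifolds.
\begin{enumerate}
\item Every positive pluriharmonic $(1,1)$-current on $M$ is the direct image of a positive pluriharmonic $(1,1)$-current on $M'$.
\item If $M$ is compact, then $M$ is balanced if and only if $M'$ is.
\end{enumerate}
\end{theorem}

\begin{theorem}\cite[Theorem 1.1]{KS21}\label{KS}
A holomorphic $p$-form $\tau$ on $V$ extends holomorphically to $Y$ if and only if, for all local K\"ahler differentials $\alpha\in\Omega_X^{n-p}$ and $\gamma\in\Omega_X^{n-p-1}$, the $n$-forms $\tau\wedge\alpha$ and $d\tau\wedge\gamma$ extend holomorphically across $E$.
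\end{theorem}

The bimeromorphic hypothesis of \cref{main} enters only through the next lemma.

\begin{lemma}\label{lem:Y}
Suppose that $X$ is bimeromorphic to a compact balanced manifold $Y_0$ satisfying the $\partial\db$-lemma. Then:
\begin{enumerate}
\item $Y$ is balanced.
\item For every real pluriharmonic $(1,1)$-current $P$ on $Y$ there is a $(2,0)$-current $\rho$ such that $P+\rho+\bar\rho$ is closed.
\item A holomorphic $2$-form on $Y$ with exact real part is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a composition $Y_1\to Y_0$ of blow-ups with smooth centers such that $Y_1\to Y$ is holomorphic. Then (1) follows from \cref{AB}(2).

The map $H^{1,1}_{BC}\to H^{1,1}_A$ from Bott-Chern to Aeppli cohomology is onto for $Y_0$. A blow-up with connected center adds to both groups only the line spanned by the exceptional divisor \cite{Ste21}, so the map is onto for $Y_1$. Both groups can be computed with forms or with currents. Pulling back forms and pushing forward currents, we see that the map is onto for $Y$. Hence $P=\Theta+\db S+\partial\bar S$, with $\Theta$ real and closed and $S$ of type $(1,0)$. Take $\rho=\partial S$ to get (2).

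For (3), pull the form back to $Y_1$ and push it forward to $Y_0$. We obtain a closed holomorphic $2$-form on $Y_0$ with exact real part. It vanishes by the Hodge decomposition.
\end{proof}

We now introduce the forms which take the place of a metric that is K\"ahler near the singular set.

\begin{definition}\label{def:test}
Let $W\subset X$ be an analytic subset of dimension at most $k$, and let $x\in W$. Embed a neighborhood of $x$ in $\C^N$ with $x=0$. A linear map $p:\C^N\to\C^k$ is \emph{adapted} to $(W,x)$ if $x$ is isolated in $W\cap p^{-1}(0)$. Given such a $p$, choose a radial cutoff function $0\leq\chi\leq1$ with small support, equal to $1$ near $x$, so that $p\neq0$ on $W\cap\supp d\chi$. Then choose $b\geq0$ on $\C^k$, equal to $1$ near $0$, with support so small that
$$
\Gamma=p^*(b\,dV_{\C^k})
$$
vanishes near $W\cap\supp d\chi$. We call $\Upsilon=\chi\Gamma$ a \emph{test form} for $(W,x)$.
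\end{definition}

The form $\Gamma$ is closed. The form $\Upsilon$ is strongly positive and compactly supported, and
\begin{equation}\label{eq:torsion}
\supp d\Upsilon\cap W=\emptyset.
\end{equation}
A generic $p$ is adapted. In particular, after a generic linear change of coordinates, all coordinate projections $\C^N\to\C^k$ are adapted. When $k=0$ we take $\Gamma=1$.

\section{Estimates for families of exact currents}\label{sec:family}

By \cref{Mic}, part (2) of \cref{main} implies part (1). Suppose that (2) fails, and put $X=X_0$. Then there are points $t_j\to0$, with $X_j=X_{t_j}$ smooth, and nonzero exact currents
$$
R_j=T_j+\sigma_j+\bar\sigma_j,\qquad T_j\geq0,
$$
on $X_j$, where $\sigma_j$ has type $(2,0)$. The equation $dR_j=0$ gives
\begin{equation}\label{eq:closed}
\partial\sigma_j=0,\qquad \db\sigma_j=-\partial T_j,\qquad dd^cT_j=0.
\end{equation}
Pulling the family back to a resolution of $B_{\rm red}$ and passing to a subsequence, we may assume that $B$ is a ball. The fibers near $X$ are connected.

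By flatness, $\pi$ is a submersion near $V$. Fix a horizontal distribution there. Transport along rays identifies each relatively compact open subset of $V$ with an open subset of $X_t$ for small $t$, and the complex structures converge smoothly as $t\to0$. Local norms and limits on $V$ refer to this identification.

Put $\|T_j\|=\int_{X_j}T_j\wedge\beta^{n-1}$, where $\beta$ is a Hermitian metric on $\cX$, and let $r=n+2$. If $\|T_j\|$ is bounded, then $T_j$ is bounded in the Sobolev space $H^{1-r}_{loc}(V)$, and so $\db\sigma_j$ is bounded in $H^{-r}_{loc}(V)$. The following lemma is a uniform version of Hartogs' theorem, in the spirit of the pseudoconcavity theory of \cite{AG62}.

\begin{lemma}\label{lem:hartogs}
There is a compact set $K_0\subset V$, depending only on $X$, with the following property. If $\|T_j\|$ is bounded and $\sigma_j$ is bounded in $H^{-r}$ near $K_0$, then $\sigma_j$ is bounded in $H^{-r}_{loc}(V)$.
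\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $x\in Z$, and let $p:\C^N\to\C^{n-2}$ be adapted to $(Z,x)$. Choose $\delta>0$ so small that $Z\cap p^{-1}(0)\cap\{|z|\leq\delta\}=\{x\}$. For large $A$, the function $\phi=|z|^2-A|p|^2$ is less than $-\delta^2$ on $Z\cap\{|z|=\delta\}$. Therefore
$$
L_x=X\cap\{|z|=\delta,\ \phi\geq-\delta^2\}
$$
is a compact subset of $V$, while $O_x=X\cap\{|z|<\delta,\ \phi>-\delta^2\}$ is a neighborhood of $x$. Cover $Z$ by finitely many $O_x$. Let $K_0$ be the union of the corresponding sets $L_x$ and $X\setminus\bigcup O_x$.

\textbf{Step 2.} Let $F\subset V$ be the closed set of points near which $\sigma_j$ is not bounded in $H^{-r}$. It is disjoint from $K_0$. Suppose that it meets some $O_x$. Shrinking $\delta$ at the outset, we may choose generators $g_a$ of the ideal of $Z$ near $\{|z|\leq\delta\}$ with $v=\log\sum|g_a|^2\leq0$. For small $\ve>0$, the function $\phi_\ve=\phi+\ve v$ has a maximum greater than $-\delta^2$ on $F\cap\{|z|\leq\delta\}$, attained at a point $y\in V$. Since $y\notin L_x$, it lies in $\{|z|<\delta\}$.

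The Levi form of $\phi_\ve$ is positive on $T_yV\cap\ker dp$, which has dimension at least two. On a coordinate $2$-plane tangent to this space,
$$
\phi_\ve=\phi_\ve(y)+\operatorname{Re}Q(w)+L(w)+o(|w|^2),
$$
with $L$ a positive Hermitian form and $Q$ a holomorphic polynomial of degree at most two. The set $\{Q=0\}$ contains a smooth curve through $0$: it is smooth there if $dQ(0)\neq0$, and otherwise it contains a line. So there is a small embedded disc centered at $y$ on which $\phi_\ve>\phi_\ve(y)$ away from the center. Its boundary does not meet $F$.

\textbf{Step 3.} Choose holomorphic coordinates $(w_1,w',t)$ on $\cX$ in which this disc lies in $\{w'=0,\ t=0\}$. Let $f_j$ be a coefficient of $\sigma_j$. Choose cutoff functions $\chi_1(w_1)$ and $\chi_2(w')$, equal to $1$ near $0$, such that $\chi_2\,d\chi_1$ is supported close to the boundary of the disc, away from $F$. Then
$$
\chi_1\chi_2f_j=\frac1{\pi w_1}*\Big(\chi_1\chi_2\frac{\partial f_j}{\partial\bar w_1}+\chi_2\frac{\partial\chi_1}{\partial\bar w_1}f_j\Big),
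$$
where the convolution is in the variable $w_1$. The expression in parentheses has fixed compact support and is bounded in $H^{-r}$. The kernel is locally integrable, so $f_j$ is bounded in $H^{-r}$ near $y$. This contradicts $y\in F$. Hence $F$ is empty.
\end{proof}

We can now normalize and pass to the limit, in the manner of the blow-up arguments in \cite[Section 4]{Sun26} and \cite{GPSS24}.

\begin{proposition}\label{prop:limit}
After multiplying the $R_j$ by positive constants and passing to a subsequence, $T_j\to T$ and $\sigma_j\to\sigma$ weakly on $V$. Here $T$ is a positive pluriharmonic $(1,1)$-current on $X$, and $R=T+\sigma+\bar\sigma$ is nonzero and exact on $V$.
\end{proposition}

\begin{proof}
Fix $\zeta\in C_c^\infty(V)$ equal to $1$ near $K_0$ and not identically zero. The operator $\db$ on $(2,0)$-forms is overdetermined elliptic, so $\sigma_j\in H^{1-r}$. If $T_j=0$, then $\sigma_j$ is holomorphic and nonzero, so $\zeta\sigma_j\neq0$. We may therefore normalize by
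$$
\|T_j\|+\|\zeta\sigma_j\|_{H^{-r}}=1.
$$
By \cref{lem:hartogs} and the interior elliptic estimate, $\sigma_j$ is bounded in $H^{1-r}_{loc}(V)$. A subsequence converges strongly in $H^{-r}_{loc}(V)$ to some $\sigma$.

View the $T_j$ as currents of bidimension $(n-1,n-1)$ in local embeddings of $\cX$. A subsequence converges to a positive pluriharmonic current $T$ supported on $X$. No mass is lost, since $\pi$ is proper, and $T$ has no mass on $Z$ by \cref{Bas}. Thus
$$
\int_VT\wedge\beta^{n-1}+\|\zeta\sigma\|_{H^{-r}}=1,
$$
and $R\neq0$ on $V$. Finally, each $R_j$ annihilates any given closed $(2n-2)$-form with compact support in $V$, once $j$ is large. So does $R$, which is therefore exact by de Rham duality.
\end{proof}

\section{Pulling back pluriharmonic currents}

In this section $X$ is any compact connected normal space. We first extend \cref{AB}(1) to generically finite maps, in a weak local form. Results of this type appear in \cite{DS07}.

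\begin{lemma}\label{lem:genfinite}
Let $g:M\to U$ be a proper surjective holomorphic map from a connected $n$-dimensional manifold to a ball $U\subset\C^n$, and let $U_1\Subset U$ be a smaller ball. For every positive pluriharmonic $(1,1)$-current $S$ on $U$, there is a positive pluriharmonic current $G$ on $g^{-1}(U_1)$ which equals $g^*S$ wherever $g$ is a local biholomorphism.
\end{lemma}

\begin{proof}
Choose a ball $U_2$ with $U_1\Subset U_2\Subset U$. By the flattening theorem \cite{Hir75}, there is a modification $U'\to U_2$, with $U'$ smooth, such that the strict transform $h:M'\to U'$ of $g$ is finite. Let $M^\circ$ be the part of $g^{-1}(U_2)$ over which $U'\to U_2$ is an isomorphism and $g$ is an unramified covering.

We claim that $g^*P$ has finite mass on $M^\circ\cap g^{-1}(\overline{U_1})$ for every positive pluriharmonic $(1,1)$-current $P$ on $U_2$. Let $P'$ be a current on $U'$ given by \cref{AB}(1). Over a small coordinate ball in $U'$, choose a smooth strictly plurisubharmonic function $\psi$ on $M'$ such that $dd^c\psi$ dominates the pull-back of a metric on $M$. The function $w=h_*\psi$ is continuous and plurisubharmonic. Off the branch locus it is smooth, and
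$$
h_*\big((dd^c\psi)^{n-1}\big)\leq(dd^cw)^{n-1}.
$$
Let $w_\delta$ be the convolutions of $w$. Taking a regularized maximum, we can replace $w_\delta$ near the boundary of the ball by a fixed function $A|z|^2-A'$, without changing it on a smaller ball. Since $dd^cP'=0$, Stokes' theorem then bounds the mass of $P'\wedge(dd^cw_\delta)^{n-1}$ on the smaller ball independently of $\delta$. Letting $\delta\to0$ proves the claim.

Let $S_\ve$ be the convolutions of $S$ on $U_2$. They are positive and pluriharmonic, and have bounded mass. The masses of $g^*S_\ve$ on $g^{-1}(\overline{U_1})$ are bounded as $\ve\to0$. Otherwise they would exceed $4^j$ along a sequence $\ve_j$, and $P=\sum2^{-j}S_{\ve_j}$ would contradict the claim. Take $G$ to be a weak limit of $g^*S_\ve$.
\end{proof}

\begin{lemma}\label{lem:nu}
Let $\mu:Y\to X$ be any log resolution, and let $T$ be a positive pluriharmonic $(1,1)$-current on $X$. Then $T$ has finite mass on $Y$. If $\hat T$ is its extension by zero, then $\nu=-dd^c\hat T$ is a closed positive current supported on $E$, with the following properties.
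\begin{enumerate}
\item It has no mass on analytic sets of dimension at most $n-2$.
\item Let $k_i=\dim\mu(E_i)$. Near a general point of $E_i$, choose coordinates $(z,y)$ on $E_i$ in which $\mu$ is $(z,y)\mapsto z\in\C^{k_i}$. There $\nu$ is the direct image of a positive $(1,1)$-current $\nu_i$ on $E_i$ which involves only the differentials $dz_a\wedge d\bar z_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statement is local on $X$. A generic linear projection gives a finite map $p:O\to U$ from a neighborhood of a given point onto a ball in $\C^n$. At each point of $V$, almost every projection is unramified. By Fubini's theorem we may therefore assume that $T$ has no mass on the ramification locus of $p$ in $V\cap O$.

Apply \cref{lem:genfinite} to $g=p\circ\mu$ and $S=p_*T$. Where $p$ is a local biholomorphism we have $T\leq p^*p_*T$. Hence $T\leq G$ on $g^{-1}(U_1)\setminus E$, and $T$ has finite mass on $Y$.

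By \cref{Bas}, $\one_EG=\sum\ell_i[E_i]$, where each $\ell_i\geq0$ is plurisubharmonic on $E_i\cap g^{-1}(U_1)$. In particular $\ell_i$ is locally bounded. Write
$$
G=\hat T+\hat T'+\sum\ell_i[E_i].
$$
Then $\hat T'$ is positive, has no mass on $E$, and is pluriharmonic off $E$. Applying $dd^c$, and using \cref{DEE} for both $\hat T$ and $\hat T'$, we get
\begin{equation}\label{eq:dom}
0\leq\nu\leq\sum(\iota_i)_*dd^c\ell_i,
\end{equation}
where $\iota_i:E_i\to Y$ is the inclusion. As $\ell_i$ is locally bounded, $dd^c\ell_i$ has no mass on proper analytic subsets of $E_i$. This gives (1).

By the support theorem for closed positive currents \cite[Chapter III, \S2]{Dem}, near a general point of $E_i$ we have $\nu=(\iota_i)_*\nu_i$, with $0\leq\nu_i\leq dd^c\ell_i$. The fibers of $\mu|_{E_i}$ are compact, so $\ell_i$ is constant on their connected components. Thus $\ell_i$ depends only on $z$, and (2) follows.
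\end{proof}

It remains to show that $\nu=0$. The local functions $\ell_i$ depend on the projection, so they do not patch. We replace them by a generalized Lelong number in the sense of Demailly \cite[Chapter III]{Dem}, which is globally defined and hence constant.

\begin{proof}[Proof of \cref{pullback}]
Suppose that $\nu\neq0$. Among the components $E_i$ on which $\nu$ has mass, choose one, say $E_1$, for which $k=k_1$ is maximal. By \cref{lem:nu} we have $k\geq1$, and
\begin{equation}\label{eq:horizontal}
\nu\wedge\mu^*\Gamma=0\quad\text{for every local $(k,k)$-form $\Gamma$ on $X$.}
\end{equation}
Put $W=\mu(E_1)$ and $m=n-1-k\geq1$. The general fiber of $E_1\to W$ has dimension $m$.

\textbf{Step 1.} Let $\cJ=\cI+\cI_W^{d_1}$. Its zero set is $W$, and $\cJ\mathcal O_Y=\cI\mathcal O_Y$ near a general point of $E_1$. Replace $Y$ by a higher log resolution, obtained by blow-ups over $W$, on which $\cJ$ becomes principal. The images of the new exceptional divisors have dimension at most $k$, and nothing changes at general points of the old ones. So \eqref{eq:horizontal} still holds, by \cref{lem:nu}.

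Let $g_a$ generate $\cJ$ on a small open set $O$, and set
$$
v=\log\sum|g_a|^2,\qquad v_\ve=\log(e^v+\ve).
$$
The form $dd^cv$ on $O\cap V$ extends to a smooth closed semipositive form $\vartheta$ on $\mu^{-1}(O)$. If the $g_a$ include generators of $\cI$, then $\vartheta$ is positive along the fibers of $E_1\to W$ at general points of $E_1$.

\textbf{Step 2.} The currents $P_\ve=T\wedge(dd^cv_\ve)^m$ are positive and pluriharmonic, of bidimension $(k,k)$. Let $\Upsilon=\chi\Gamma$ be a test form for $(W,x)$, with $x\in W\cap O$. Since $dd^cT=0$,
\begin{equation}\label{eq:LJ}
\int P_\ve\wedge\Upsilon=\int T\wedge\Big[(dd^cv_\ve)^m\wedge\Upsilon-dd^c\big(v_\ve(dd^cv_\ve)^{m-1}\wedge\Upsilon\big)\Big].
\end{equation}
By \eqref{eq:torsion}, the form in brackets vanishes on a fixed neighborhood of $W$. It therefore converges smoothly as $\ve\to0$. Using all coordinate projections in generic coordinates, we see that the $P_\ve$ have locally bounded mass. By \cref{Bas}, any weak limit has the form
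\begin{equation}\label{eq:P0}
P_0=\mu_*(\hat T\wedge\vartheta^m)+\ell[W],
\end{equation}
where $\ell\geq0$ is weakly plurisubharmonic on $W\cap O$. Passing to the limit in \eqref{eq:LJ} gives
\begin{equation}\label{eq:ell}
\int_W\ell\,\Upsilon=-\int_Y\hat T\wedge\Lambda_v\wedge\vartheta^{m-1}.
\end{equation}
Here $\Lambda_v$ is the smooth extension to $Y$ of the form $dd^c(\chi v)\wedge\Gamma$ on $V$. It is closed and compactly supported in $\mu^{-1}(O)$, and it is the product of $\mu^*\Gamma$ with a smooth form.

\textbf{Step 3.} We claim that $\ell$ does not depend on the choices made. Another system of generators gives $v'=v+u$ and $\vartheta'=\vartheta+dd^cu$, with $u$ smooth on $\mu^{-1}(O)$. Then
$$
\Lambda_{v'}\wedge\vartheta'^{\,m-1}-\Lambda_v\wedge\vartheta^{m-1}
=dd^c\Big(u\,\mu^*\Upsilon\wedge\vartheta'^{\,m-1}+u\,\Lambda_v\wedge\sum_{a+b=m-2}\vartheta^a\wedge\vartheta'^{\,b}\Big).
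$$
The form in parentheses is a smooth, compactly supported multiple of $\mu^*\Gamma$. By \eqref{eq:horizontal}, its $dd^c$ pairs to zero with $\hat T$. So the right side of \eqref{eq:ell} is independent of the generators, and it is clearly independent of the subsequence. Near a smooth point of $W$ we may take $p$ to restrict to coordinates on $W$ and let $b$ vary, so these integrals determine $\ell$. This proves the claim.

\textbf{Step 4.} The local functions $\ell$ thus define a weakly plurisubharmonic function on the compact irreducible space $W$, which must be constant. Since $dd^cP_0=0$, \eqref{eq:P0} gives $\mu_*(\nu\wedge\vartheta^m)=0$. Hence the positive measure
$$
\nu\wedge\vartheta^m\wedge\mu^*\beta^{k-1}
$$
vanishes. In the coordinates of \cref{lem:nu}(2), the current $\nu_1$ involves only the $k$ variables $z$, while $\vartheta$ is positive in the $m$ variables $y$. So $\nu_1=0$ at general points of $E_1$. By \cref{lem:nu}(1), $\nu$ has no mass on $E_1$, a contradiction.
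\end{proof}

We return to the resolution fixed in Section 2. The next statement is the negativity lemma of birational geometry (see \cite[Lemma 3.39]{KM98}), adapted to pluriharmonic currents.

\begin{lemma}\label{lem:negativity}
Let $\hat T$ be a positive pluriharmonic $(1,1)$-current on $Y$ with no mass on $E$. Suppose that there are $a_i\in\mathbb R$ such that
$$
\int_Y\hat T\wedge\Xi=\sum a_i\int_{E_i}\Xi
$$
for every closed $(n-1,n-1)$-form $\Xi$. Then $a_i\leq0$ for all $i$.
\end{lemma}

\begin{proof}
Suppose that $c=\max a_i/d_i$ is positive, the maximum being attained at $i=1$. The current $P=\hat T+\sum(cd_i-a_i)[E_i]$ is positive and pluriharmonic, and has no mass on $E_1$. It satisfies $\int P\wedge\Xi=c\int_D\Xi$ for all closed $\Xi$.

Let $W=\mu(E_1)$ and $k=\dim W$. Let $\Upsilon$ be a test form for $W$ at a general point, with $p$ restricting to coordinates on $W$. With $\theta$ as in \eqref{eq:theta}, put $\Lambda=\theta^{n-2-k}\wedge\mu^*\Upsilon$. This form is strongly positive, it is closed on a neighborhood $N$ of $E_1$, and $\int_{E_1}\theta\wedge\Lambda>0$.

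Choose a metric on $\mathcal O(E_1)$ for which the canonical section $s$ has $|s|=1$ outside a compact subset of $N$. Write $dd^c\log|s|^2=[E_1]-\Theta$. Then $\Xi=\Theta\wedge\Lambda$ is closed, and \eqref{eq:theta} gives
$$
\int P\wedge\Xi=c\int_D\Theta\wedge\Lambda=-c\int_Y\theta\wedge\Theta\wedge\Lambda=-c\int_{E_1}\theta\wedge\Lambda<0.
$$
On the other hand, $f_\ve=\log\frac{|s|^2+\ve}{1+\ve}$ is supported in $N$, and
$$
\Theta+dd^cf_\ve\geq\frac{\ve}{|s|^2+\ve}\,\Theta.
$$
Since $dd^cf_\ve\wedge\Lambda=dd^c(f_\ve\Lambda)$ and $dd^cP=0$, we obtain
$$
\int P\wedge\Xi\geq\int\frac{\ve}{|s|^2+\ve}\,P\wedge\Theta\wedge\Lambda.
$$
The right side tends to zero with $\ve$, because $P$ has no mass on $E_1$. This is a contradiction.
\end{proof}

\section{Reduction to a key estimate}

We resume the setting of \cref{sec:family}. Let $R=T+\sigma+\bar\sigma$ be the limit given by \cref{prop:limit}. To use \eqref{eq:HR} we must regularize $R_j$ without losing the positivity of $T_j$. We do this by averaging over local automorphisms, as is customary on homogeneous manifolds \cite{FS05}. The automorphisms are those of a neighborhood of a singular point in the total space.

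Fix $x\in Z$. The sheaf of holomorphic vector fields on $\cX$ tangent to the fibers is coherent. Take generators near $x$, and multiply them by high powers of generators of the ideal of $Z$ in $\cX$. We obtain vector fields $\xi_1,\dots,\xi_q$ on a neighborhood $\cU$ of $x$ in $\cX$ such that:
\begin{itemize}
\item they are tangent to the fibers and vanish on $Z$;
\item they span the tangent space of the fiber wherever $\pi$ is a submersion;
\item their restrictions to $X$ lift to holomorphic vector fields on $\mu^{-1}(\cU\cap X)$ which vanish on $E$.
\end{itemize}
The last property can be arranged because the lifts are a priori meromorphic, with poles only along $E$.

Let $\Phi_s=\exp(s_1\xi_1)\circ\dots\circ\exp(s_q\xi_q)$ for small $s\in\C^q$. Let $\kappa_\ve$ be a smooth radial probability density supported in $\{|s|\leq\ve\}$. On a fixed smaller neighborhood of $x$, and for small $\ve$, define
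$$
\cA_\ve u=\int\Phi_s^*u\;\kappa_\ve(s)\,dV(s).
$$
This operator acts on currents on the smooth fibers, on $V$, and on $Y$. It has the following properties.
\begin{enumerate}
\item[(A1)] It commutes with $\partial$, $\db$ and conjugation, and it preserves types and positivity. On $Y$ it preserves the property of having no mass on $E$.
\item[(A2)] If $\tau$ is a holomorphic form on $V$, then $\cA_\ve\tau=\tau$. This is the mean value property of the holomorphic map $s\mapsto\Phi_s^*\tau$.
\item[(A3)] Let $K$ be a compact set on which $\pi$ is a submersion. If $\ve$ is small, depending on $K$, then near $K$ the operator $\cA_\ve$ is given on each fiber by a smooth kernel, depending smoothly on $t$. Indeed, $s\mapsto\Phi_s(y)$ is then a submersion into the fiber, for $|s|\leq\ve$ and $y$ near $K$.
\end{enumerate}

\begin{proposition}\label{prop:key}
Let $p:\C^N\to\C^{n-2}$ be adapted to $(Z,x)$, and let $\alpha=dp_1\wedge\dots\wedge dp_{n-2}$. There are $\ve>0$ and a neighborhood $O$ of $x$ in $X$ such that $u=\cA_\ve\sigma\wedge\alpha$ is square integrable on $O\cap V$.
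\end{proposition}

Since $u$ has type $(n,0)$, its $L^2$-norm does not depend on a metric. In particular $u$ is square integrable on $\mu^{-1}(O)$. The proposition is proved in the next section. To exploit it, we need the following removability statement.

\begin{lemma}\label{lem:removable}
On an open subset of $Y$, let $P$ be a positive pluriharmonic $(1,1)$-current with no mass on $E$, let $\alpha$ be a closed holomorphic $(n-2)$-form, and let $u$ be an $(n,0)$-form in $L^2_{loc}$. If $\db u+\partial P\wedge\alpha=0$ off $E$, then the same equation holds across $E$.
\end{lemma}

\begin{proof}
Work in a coordinate ball with Euclidean metric $\omega$, on which $E=\{s=0\}$ and $|s|<1$. Let $\varrho$ be smooth, convex and nondecreasing, with $\varrho=0$ on $(-\infty,0]$ and $\varrho(1)=1$. The functions $w_k=\varrho(1+k^{-1}\log|s|^2)$ are smooth and plurisubharmonic, take values in $[0,1]$, vanish near $E$, and tend to $1$ locally uniformly off $E$.

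For a cutoff function $\zeta$ we have $\int P\wedge dd^c(\zeta^2w_k^2)\wedge\omega^{n-2}=0$. Expand this identity, discard the nonnegative term containing $w_k\,dd^cw_k$, and absorb the mixed term by the Cauchy-Schwarz inequality. This gives
\begin{equation}\label{eq:cacc}
\int\zeta^2P\wedge\sqrt{-1}\,\partial w_k\wedge\db w_k\wedge\omega^{n-2}\leq C,
\end{equation}
with $C$ independent of $k$. The same holds with $\omega$ in place of $P$.

Let $\eta_k=\varrho_1(w_k)$, where $\varrho_1:[0,1]\to[0,1]$ is smooth, $\varrho_1(0)=0$, and $\varrho_1=1$ near $1$. The $\eta_k$ satisfy the same two bounds and vanish near $E$, and the sets $\supp d\eta_k$ shrink to $E$. For a compactly supported $(0,n-1)$-form $\psi$, the equation off $E$ gives
$$
\int u\wedge\db(\eta_k\psi)+\int P\wedge\alpha\wedge\partial(\eta_k\psi)=0.
$$
By the Cauchy-Schwarz inequality and \eqref{eq:cacc}, the terms containing $d\eta_k$ are bounded by
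$$
C\Big(\int_{N_k}|u|^2\Big)^{1/2}+C\Big(\int_{N_k}P\wedge\omega^{n-1}\Big)^{1/2},\qquad N_k=\supp d\eta_k\cap\supp\psi.
$$
This tends to zero, since $P$ has no mass on $E$. Letting $k\to\infty$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:reduction}
\cref{prop:key} implies \cref{main}.
\end{theorem}

\begin{proof}
By \cref{pullback}, the extension by zero $\hat T$ is positive and pluriharmonic on $Y$. By \cref{lem:Y}(2) there is a $(2,0)$-current $\rho$ on $Y$ with
$$
\partial\rho=0,\qquad\db\rho=-\partial\hat T.
$$
The equations \eqref{eq:closed} pass to the limit, so $\tau=\sigma-\rho$ is a closed holomorphic $2$-form on $V$.

\textbf{Step 1.} We show that $\tau$ extends holomorphically to $Y$. Let $x$, $\alpha$, $\ve$, $O$ and $u$ be as in \cref{prop:key}, and put $P=\cA_\ve\hat T$. By (A1) and \cref{lem:removable}, on all of $\mu^{-1}(O)$ we have
$$
\db u=-\partial P\wedge\alpha=\db(\cA_\ve\rho\wedge\alpha).
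$$
Hence $u-\cA_\ve\rho\wedge\alpha$ is a holomorphic $n$-form there. By (A2) it equals $\tau\wedge\alpha$ off $E$. Thus $\tau\wedge\alpha$ extends across $E$ over a neighborhood of $x$.

Taking for $p$ the coordinate projections in generic coordinates, we obtain forms $\alpha$ which generate $\Omega^{n-2}_X$ near $x$. Since $x\in Z$ is arbitrary and $d\tau=0$, \cref{KS} shows that $\tau$ extends to $Y$.

\textbf{Step 2.} Put $\hat\sigma=\rho+\tau$. The current $\hat R=\hat T+\hat\sigma+\bar{\hat\sigma}$ is closed on $Y$ and restricts to the exact current $R$ on $V$. The kernel of $H^2(Y,\mathbb R)\to H^2(V,\mathbb R)$ is spanned by the classes of the $E_i$. So there are real numbers $a_i$ such that $\hat R-\sum a_i[E_i]$ is exact. Pairing with closed $(n-1,n-1)$-forms, we see that \cref{lem:negativity} applies. Therefore all $a_i\leq0$.

Let $\omega_Y$ be a balanced metric on $Y$, as given by \cref{lem:Y}(1). Then
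$$
0\leq\int_Y\hat T\wedge\omega_Y^{n-1}=\sum a_i\int_{E_i}\omega_Y^{n-1}\leq0.
$$
Hence $\hat T=0$ and all $a_i=0$. Now $\hat\sigma$ is a holomorphic $2$-form with exact real part, so it vanishes by \cref{lem:Y}(3). Thus $R=0$, which contradicts \cref{prop:limit}.
\end{proof}

\section{End of proof of the key estimate}

\begin{proof}[Proof of \cref{prop:key}]
Let $\Upsilon=\chi\Gamma$ be a test form for $(Z,x)$ associated with $p$. We regard it as a form on the nearby fibers, using an embedding of a neighborhood of $x$ in $\C^N\times B$. We choose its support inside a neighborhood of $x$ on which the composition of two averaging operators is defined.

By \eqref{eq:torsion}, there is a compact smoothly bounded domain $U\subset V$, also contained in that neighborhood, such that
\begin{equation}\label{eq:U}
X_j\cap\supp d\Upsilon\subset\operatorname{int}U\qquad\text{for all large }j.
\end{equation}
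Fix $\ve>0$ so small that (A3) applies near $U$.

\textbf{Step 1.} Since $X_j$ is smooth, (A3) allows us to choose $\ve_j\to0$ such that $\cA_{\ve_j}$ is smoothing near $X_j\cap\supp\Upsilon$ and near all its images under $\Phi_s$, $|s|\leq\ve$. Write $R_j=dS_j$, and put
$$
\tilde S_j=\cA_\ve\cA_{\ve_j}S_j,\qquad\tilde R_j=d\tilde S_j=\tilde T_j+\tilde\sigma_j+\bar{\tilde\sigma}_j.
$$
These forms are smooth near $X_j\cap\supp\Upsilon$, and $\tilde T_j\geq0$ by (A1). Since $\ve_j\to0$, we have $\cA_{\ve_j}R_j\to R$ weakly on $V$ near $x$. Consequently $\tilde\sigma_j\to\cA_\ve\sigma$ weakly. As $\ve$ is fixed, (A3) also shows that $\tilde R_j$ is smooth and bounded in $C^\infty$ near $U$, where it is exact. We may take $\ve_j$ small enough that $\tilde S_j$ is smooth near $U$ as well.

\textbf{Step 2.} By comparison of types,
$$
\tilde R_j^2\wedge\Upsilon=\tilde T_j^2\wedge\Upsilon+2\,\tilde\sigma_j\wedge\bar{\tilde\sigma}_j\wedge\Upsilon.
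$$
The first term on the right is nonnegative. With $u_j=\tilde\sigma_j\wedge\alpha$, the second equals
$$
c_n\,\chi\,(b\circ p)\,(\sqrt{-1})^{n^2}u_j\wedge\bar u_j
$$
for a constant $c_n>0$. Stokes' theorem therefore gives
\begin{equation}\label{eq:energy}
c_n\int_{X_j}\chi\,(b\circ p)\,(\sqrt{-1})^{n^2}u_j\wedge\bar u_j
\leq\int_{X_j}\tilde R_j^2\wedge\Upsilon
=\int_U\tilde S_j\wedge\tilde R_j\wedge d\Upsilon.
\end{equation}
By \eqref{eq:U}, the error term only involves the non-degenerate region.

\textbf{Step 3.} We have no bound for $\tilde S_j$, but the last integral does not depend on the choice of primitive on $U$. Indeed, if $\gamma$ is a closed $1$-form on $U$, then
$$
\int_U\gamma\wedge\tilde R_j\wedge d\Upsilon=-\int_Ud\big(\gamma\wedge\tilde S_j\wedge d\Upsilon\big)=0,
$$
because $d\Upsilon$ has compact support in the interior of $U$. The forms $\tilde R_j$ are exact and bounded in $C^\infty(U)$. By Hodge theory on the fixed manifold with boundary $U$, they have primitives which are bounded in $C^0(U)$. Using these in \eqref{eq:energy}, we obtain
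$$
\int_{X_j}\chi\,(b\circ p)\,(\sqrt{-1})^{n^2}u_j\wedge\bar u_j\leq C,
$$
with $C$ independent of $j$.

Let $O$ be a neighborhood of $x$ in $X$ near whose closure $\chi\,(b\circ p)=1$. On $O\cap V$ the forms $u_j$ converge weakly to $u=\cA_\ve\sigma\wedge\alpha$. By lower semicontinuity, the $L^2$-norm of $u$ on every compact subset of $O\cap V$ is bounded by the same constant. Hence $u$ is square integrable on $O\cap V$.
\end{proof}

Together with \cref{thm:reduction}, this proves \cref{main} and answers \cref{question}.

\end{document}
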